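\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Que}{Question}
\newtheorem{Thm}{Theorem}
\newtheorem{Corl}{Corollary}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Def}[Lm]{Definition}
\newtheorem{Prop}[Lm]{Proposition}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\cal A}}
\def\cH{{\cal H}}
\def\cN{{\cal N}}
\def\cP{{\cal P}}
\def\cT{{\cal T}}
\def\fa{{\mathfrak a}}
\def\Sing{\operatorname{Sing}}
\def\supp{\operatorname{supp}}
\def\Lip{\operatorname{Lip}}
\def\htop{h_{\rm top}}

\title{Non-hyperbolic closed geodesics in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the geodesic flow of a closed real-analytic manifold of nonpositive curvature is Anosov as soon as all closed geodesics are hyperbolic. If the fundamental group is Gromov hyperbolic, then non-hyperbolic closed geodesics approximate every non-hyperbolic ergodic measure, and their growth rate equals the entropy of the singular set. For $C^\infty$ metrics these statements fail in every dimension at least three: up to reversal of time, the singular set can be a suspension of an arbitrary subshift.
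\end{abstract}

\section{Introduction}

Can the failure of uniform hyperbolicity be read off from the periodic orbits of a system? When it cannot, how complicated can the set responsible for the failure be? We study these questions for geodesic flows in nonpositive curvature, where the answers turn out to depend on the regularity of the metric.

If perturbations are allowed, periodic orbits are known to suffice in several settings. For example, the geodesic flow of a closed surface is Anosov if the closed geodesics of all $C^2$-close metrics are hyperbolic \cite{CM,KS}. For a single system the situation is different: there are surface diffeomorphisms that are not uniformly hyperbolic although all of their ergodic measures are hyperbolic \cite{CLR}.

Throughout the paper, $M$ is a closed connected Riemannian manifold of dimension $n\ge 2$ and nonpositive sectional curvature. We denote by $g^t$ the geodesic flow on the unit tangent bundle $SM$, and by $\gamma_v$ the geodesic with initial velocity $v$. An ergodic measure, or a closed geodesic, is \emph{hyperbolic} if its only zero Lyapunov exponent is that of the flow direction.

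\begin{Def}[Singular set]
A vector $v\in SM$ is \emph{singular} if $\gamma_v$ carries a non-zero parallel Jacobi field orthogonal to it. The singular vectors form a compact invariant set $\Sing$.
\end{Def}

The basic criterion is due to Eberlein \cite{E}.

\medskip
\noindent{\bf Theorem.} {\em The geodesic flow of $M$ is Anosov if and only if $\Sing=\emptyset$.}
\medskip

The non-hyperbolic ergodic measures are exactly those supported on $\Sing$ (see Lemma~\ref{l.zero}). Hence in nonpositive curvature a flow that is not Anosov always has such a measure. This leaves the following question.

\begin{Que}\label{q.main}
If the geodesic flow of $M$ is not Anosov, must $M$ contain a non-hyperbolic closed geodesic?
\end{Que}

This is the infinitesimal form of the flat closing problem. A \emph{flat} is a totally geodesic isometric immersion of $\RR^2$. The closest result to ours is the theorem of Bangert and Schroeder \cite{BS}: \emph{if $M$ is real-analytic and contains a flat, then it contains a compact flat.} It does not answer Question~\ref{q.main}, because a parallel Jacobi field need not come from a flat. For instance, when $\pi_1(M)$ is Gromov hyperbolic there are no flats at all, while $\Sing$ may have positive entropy. Knieper \cite{Kn} proved that in rank one the entropy of $\Sing$ is smaller than that of the whole flow; see also \cite{BCFT}. This bounds the number of homotopy classes of singular closed geodesics from above, but produces none. We know of no earlier answer to Question~\ref{q.main} in dimension at least three.

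\medskip
\noindent{\bf Main result.} {\em The answer to Question~\ref{q.main} is positive for real-analytic metrics, and negative for $C^\infty$ metrics in every dimension $n\ge3$.}
\medskip

We begin with the analytic case.

\begin{Thm}\label{t.anosov}
Let $M$ be a closed real-analytic Riemannian manifold of nonpositive curvature. If every closed geodesic of $M$ is hyperbolic, then the geodesic flow is Anosov.
\end{Thm}

This follows from a statement about individual measures. Let $\cN(T)$ be the number of closed orbits in $\Sing$ of period at most $T$. Entropies refer to the time-one map.

\begin{Thm}\label{t.measure}
Let $M$ be as in Theorem~\ref{t.anosov} and let $\mu$ be a non-hyperbolic ergodic measure. Then at least one of the following holds:
\begin{itemize}
\item[(a)] for $\mu$-almost every $v$, the geodesic $\gamma_v$ lies in a flat;
\item[(b)] $\mu$ is a weak-$*$ limit of measures supported on non-hyperbolic closed geodesics, and $\liminf_{T\to\infty}\frac1T\log\cN(T)\ge h_\mu$.
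\end{itemize}
\end{Thm}

\begin{Corl}\label{c.hyp}
Let $M$ be as in Theorem~\ref{t.anosov}. Assume that $\pi_1(M)$ is Gromov hyperbolic and that the geodesic flow is not Anosov. Then periodic measures are dense among the ergodic measures of $\Sing$, and
$$
\lim_{T\to\infty}\frac1T\log\cN(T)=\htop(g^1|_{\Sing}).
$$
\end{Corl}

For smooth metrics the singular set can be arbitrarily complicated. By a \emph{subshift} we mean a non-empty closed shift-invariant subset of $\{1,\dots,k\}^\ZZ$.

\begin{Thm}\label{t.smooth}
For every $n\ge3$ there is a closed $n$-manifold $M$ with Gromov hyperbolic fundamental group and the following property. For every subshift $Y$ there is a $C^\infty$ metric of nonpositive curvature on $M$ such that
$$
\Sing=\Gamma\sqcup(-\Gamma),
$$
where $\Gamma$ is a compact invariant set on which the geodesic flow is topologically conjugate to a suspension flow over $Y$ with a continuous roof function.
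\end{Thm}

There are infinite minimal subshifts of positive entropy \cite{HK}, and their suspensions have positive entropy and no closed orbits. We therefore obtain the following.

\begin{Corl}\label{c.smooth}
In every dimension $n\ge3$ there is a closed $C^\infty$ manifold of nonpositive curvature all of whose closed geodesics are hyperbolic, and whose geodesic flow has a non-hyperbolic ergodic measure of positive entropy. In particular, this flow is not Anosov.
\end{Corl}

Katok's closing lemma \cite{K} cannot be applied directly in Theorem~\ref{t.measure}: the measure is not hyperbolic, and a closed orbit that merely passes near $\Sing$ has no reason to belong to it. We work instead on the smallest analytic set containing the support of $\mu$. We show that a zero exponent tangent to this set produces flats. If there is no such exponent, Katok's argument can be run inside the set. Invariant analytic and subanalytic sets were used in related problems by Bangert and Schroeder \cite{BS} and by Zeghib \cite{Z}.

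Two matters are left aside. Theorem~\ref{t.smooth} says nothing about smooth surfaces, where the issue is the structure of geodesics of zero curvature; see \cite{BM}. Also, in case (a) of Theorem~\ref{t.measure} we obtain a non-hyperbolic closed geodesic, but no approximation of the measure.

\begin{Que}
For a real-analytic metric of nonpositive curvature, is every non-hyperbolic ergodic measure a limit of measures on non-hyperbolic closed geodesics?
\end{Que}

The plan of the paper is the following. Section~\ref{s.zero} describes the zero Lyapunov exponents in terms of Jacobi fields. Section~\ref{s.closure} studies the analytic closure of a non-hyperbolic measure. In Section~\ref{s.closing} we close orbits inside it and prove the results for analytic metrics. The smooth examples are constructed in Section~\ref{s.smooth}.

\section{Non-hyperbolic ergodic measures and parallel Jacobi fields}\label{s.zero}

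We use the Sasaki metric on $SM$, and write $X$ for the generator of the flow, so that $|X|=1$. The bundle $\cH=X^\perp$ is invariant. Its fiber $\cH(v)$ is identified with $v^\perp\times v^\perp$ in such a way that
$$
Dg^t(J(0),J'(0))=(J(t),J'(t))
$$
for each Jacobi field $J$ orthogonal to $\gamma_v$.

For $w\in v^\perp$ let $w(t)$ be its parallel transport along $\gamma_v$, and put
$$
\cP(v)=\{w\in v^\perp:\ R(w(t),\dot\gamma_v(t))\dot\gamma_v(t)=0\ \text{ for all }t\in\RR\}.
$$
Thus $v\in\Sing$ if and only if $\cP(v)\neq0$. For $w,u\in\cP(v)$ the field $w(t)+tu(t)$ is a Jacobi field, so
\begin{equation}\label{e.shear}
Dg^t(w,u)=(w(t)+tu(t),\,u(t)).
\end{equation}

We recall some standard facts; see \cite{B,E}. The orthogonal Jacobi fields that are bounded on $(-\infty,0]$ form a continuous invariant subbundle $G\subset\cH$ of dimension $n-1$. For such a field, $|J(t)|$ is non-decreasing and $|J'|\le C|J|$, with $C$ depending only on $M$. Moreover, two distinct geodesics of the universal cover that stay at bounded distance bound a totally geodesic flat strip.

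The next lemma is a form of a known relation between Green bundles and Lyapunov exponents \cite{FM,A}. We include its short proof.

\begin{Lm}\label{l.zero}
Let $\mu$ be an ergodic measure, and let $\cH=E^-\oplus E^0\oplus E^+$ be the Oseledets splitting according to the sign of the exponent. Then $E^0(v)=\cP(v)\times\cP(v)$ for $\mu$-almost every $v$. In particular, $\mu$ is non-hyperbolic if and only if $\supp\mu\subset\Sing$.
\end{Lm}

\begin{proof}
By \eqref{e.shear}, $\cP\times\cP\subset E^0$. It remains to compare dimensions.

The invariant bundle $G$ is the sum of its intersections with $E^-$, $E^0$ and $E^+$, and the first of these is zero. The cocycle on $\cH$ is symplectic, so $\dim E^-=\dim E^+$. Hence $G^0=G\cap E^0$ satisfies
$$
\dim G^0\ge n-1-\dim E^+=\tfrac12\dim E^0 .
$$

On $G^0$ use the norm $|J(0)|$, which is uniformly equivalent to the Sasaki norm. The map $Dg^1$ does not decrease this norm, so the logarithm of its Jacobian on $G^0$ is non-negative. The integral of this logarithm is a sum of zero exponents. Therefore $Dg^1|_{G^0}$ is an isometry almost everywhere.

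Consequently, for almost every $v$ and every $J\in G^0(v)$, the monotone function $|J(t)|$ is constant. Since
$$
(|J|^2)''=2|J'|^2-2\langle R(J,\dot\gamma_v)\dot\gamma_v,J\rangle\ge 2|J'|^2,
$$
the field $J$ is parallel. Thus $\dim\cP\ge\dim G^0\ge\frac12\dim E^0$.
\end{proof}

Applied to periodic measures, the lemma says that a closed geodesic is non-hyperbolic if and only if it is singular.

\section{The analytic closure of a measure: regular part and tangent exponents}\label{s.closure}

In this section and the next, $M$ is real-analytic and $\mu$ is an ergodic measure supported on $\Sing$. Let $\cA$ be the ring of real-analytic functions on $SM$. We use two classical facts.
\begin{description}
\item[A1)] Every tangent vector of $SM$ is the value of a global analytic vector field. This follows from the existence of an analytic embedding in a Euclidean space \cite{Mo}.
\item[A2)] The ring $\cA$ is Noetherian \cite{F}.
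\end{description}
Fix $a\in(0,1]$ such that $\mu$ is ergodic for $f=g^a$. All but countably many $a$ have this property \cite{PS}.

\subsection{The regular part}

Define a non-negative symmetric operator $B(v)$ on $v^\perp$ by
$$
\langle B(v)w,w\rangle=-\int_0^1\langle R(w(t),\dot\gamma_v(t))\dot\gamma_v(t),w(t)\rangle\,dt .
$$
It depends analytically on $v$. The integrand is non-positive and analytic in $t\in\RR$. So if $B(v)w=0$, the integrand vanishes for all real $t$. As the operator $R(\cdot,\dot\gamma_v)\dot\gamma_v$ is semidefinite, we get
\begin{equation}\label{e.B}
\ker B(v)=\cP(v),\qquad \Sing=\{\det B=0\}.
\end{equation}

Let $\fa\subset\cA$ be the ideal of functions vanishing on $\supp\mu$. By {\bf A2)} it is generated by the components of an analytic map $\Phi\colon SM\to\RR^m$. Put $V=\Phi^{-1}(0)$. By \eqref{e.B},
$$
\supp\mu\subset V\subset\Sing .
$$

The ideal $\fa$ is invariant under the flow. Hence $\Phi\circ g^t=A_t\,\Phi$ for some matrix $A_t$ with entries in $\cA$. It follows that $V$ is invariant and that
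\begin{equation}\label{e.dphi}
D_{g^tv}\Phi\circ D_vg^t=A_t(v)\,D_v\Phi\qquad(v\in V,\ t\in\RR).
\end{equation}
Using this for $t$ and $-t$, we see that the bundle $\ker D\Phi$ over $V$ is invariant.

Let $r$ be the largest rank of $D\Phi$ on $\supp\mu$. At a point of $V$, the differential of any element of $\fa$ is a combination of the components of $D\Phi$. Therefore
\begin{equation}\label{e.minors}
\det(Y_ip_j)_{1\le i,j\le r+1}\in\fa
\end{equation}
for all analytic vector fields $Y_i$ and all $p_j\in\fa$. By {\bf A1)}, the rank of $D\Phi$ is at most $r$ on all of $V$. The set
$$
N=\{v\in V:\ \operatorname{rank}D_v\Phi=r\}
$$
is invariant, is open in $V$, and meets $\supp\mu$. By ergodicity, $\mu(N)=1$.

The set $N$ need not be compact, so we need a measure of its degeneration. For $v\in N$, let $\sigma(v)>0$ be the minimum of $1$ and the smallest non-zero singular value of $D_v\Phi$. If $r=0$, put $\sigma=1$.

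\begin{Lm}\label{l.regular}
The set $N$ is an analytic submanifold, with $T_vN=\ker D_v\Phi$. There are $c,C>0$ such that the following holds for every $v\in N$. In the box
$$
\{\exp_v(z+y):\ z\in T_vN,\ y\perp T_vN,\ |z|,|y|<c\,\sigma(v)\}
$$
the set $V$ is contained in $N$ and equals the image of a map
$$
\theta_v(z)=\exp_v(z+u_v(z)),\qquad z\in T_vN,\quad |z|<c\,\sigma(v),
$$
where $u_v(z)\perp T_vN$, $u_v(0)=0$, $Du_v(0)=0$ and $\|D^2u_v\|\le C/\sigma(v)$.
\end{Lm}

\begin{proof}
Compose $\Phi$ with the orthogonal projection onto the image of $D_v\Phi$. In an orthonormal basis this gives a map $p=(p_1,\dots,p_r)$ with $p_j\in\fa$. Its $C^2$ norm is bounded independently of $v$. The restriction of $D_vp$ to $(\ker D_v\Phi)^\perp$ is invertible, with inverse of norm at most $1/\sigma(v)$.

If $c$ is small, then in the coordinates $(z,y)$ the derivative of $p$ varies by less than $\sigma(v)/4$ on the box. By the implicit function theorem, the zero set $Z$ of $p$ in the box is a graph with the stated bounds. It is a connected analytic submanifold, along which $Dp$ has rank $r$, and it contains the part of $V$ lying in the box. It remains to prove that $Z\subset V$. We use an argument of Whitney \cite{W}.

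Choose analytic vector fields $Y_1,\dots,Y_r$ such that $\Delta=\det(Y_ip_j)$ does not vanish at $v$. For an analytic vector field $Y$ and $q\in\cA$, let $\widehat Yq$ be the determinant of the matrix obtained by applying $Y_1,\dots,Y_r,Y$ to $p_1,\dots,p_r,q$. Then $\widehat Y$ is an analytic vector field with three properties:
\begin{itemize}
\item $\widehat Yp_j=0$ for every $j$, so $\widehat Y$ is tangent to $Z$;
\item $\widehat Y(v)=\Delta(v)Y(v)$ whenever $Y(v)\in T_vZ$;
\item $\widehat Y\fa\subset\fa$, by \eqref{e.minors}.
\end{itemize}
The fields $\widehat Y$ thus span $T_vZ$, and all iterated derivatives of any $q\in\fa$ along them vanish at $v$. So $q|_Z$ has zero Taylor series at $v$, and by analyticity $q$ vanishes on $Z$.
\end{proof}

Call a positive measurable function $\ell$ \emph{tempered} if $\frac1k\log\ell(f^kv)\to0$ as $k\to\pm\infty$, for almost every $v$.

\begin{Lm}\label{l.tempered}
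The ratio $\sigma\circ f/\sigma$ is bounded away from $0$ and $\infty$ on $N$, and $\sigma$ is tempered.
\end{Lm}

\begin{proof}
The first claim follows from \eqref{e.dphi} with $t=\pm a$, since $A_{\pm a}$ and $Dg^{\pm a}$ are bounded. Birkhoff's theorem applied to $\log(\sigma\circ f/\sigma)$ shows that $\frac1k\log\sigma(f^kv)$ has limits as $k\to\pm\infty$ almost everywhere. They are zero by Poincar\'e recurrence.
\end{proof}

\subsection{Tangent zero exponents produce flats}

Put $E(v)=T_vN\cap\cH(v)$. This is an invariant bundle over $N$, and $T_vN=\RR X(v)\oplus E(v)$.

\begin{Prop}\label{p.dichotomy}
Either $\gamma_v$ lies in a flat for $\mu$-almost every $v$, or all Lyapunov exponents of $\mu$ along $E$ are non-zero.
\end{Prop}

\begin{proof}
For $v\in SM$ consider the linear map
$$
\Psi_v\colon v^\perp\to v^\perp\times\RR^m,\qquad \Psi_v(w)=\big(B(v)w,\ D_v\Phi(w,0)\big).
$$
It depends analytically on $v$. For $v\in N$, its kernel consists of those $w\in\cP(v)$ for which $(w,0)$ is tangent to $N$. By \eqref{e.shear}, the dimension of this kernel is invariant under the flow.

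Let $s$ be the largest rank of $\Psi$ on $\supp\mu$. The squared Hilbert--Schmidt norm of $\bigwedge^{s+1}\Psi_v$ is an analytic function vanishing on $\supp\mu$, so it vanishes on $V$. Hence the subset of $V$ where $\Psi$ has rank $s$ is open in $V$. It has positive measure, because it meets $\supp\mu$. Its intersection $N_0$ with $N$ is invariant, so $\mu(N_0)=1$. Over $N_0$, the kernels of $\Psi$ form an analytic vector bundle.

\smallskip
\emph{Case 1: this bundle is non-zero.} Given $v\in N_0$, choose a local section $w$ with $w(v)\ne0$. The vector field $(w,0)$ is tangent to $N_0$. Let $v_\tau$ be its integral curve with $v_0=v$.

The Jacobi field $\partial_\tau\gamma_{v_\tau}(t)$ has initial data $(w(v_\tau),0)$ with $w(v_\tau)\in\cP(v_\tau)$. So it is parallel, and its norm is independent of $t$. Thus, in the universal cover, $\gamma_{v_\tau}$ stays at bounded distance from $\gamma_v$. For small $\tau\ne0$ these geodesics are distinct, since the base point moves orthogonally to $\gamma_v$. Hence they bound a flat strip.

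Let $\Pi$ be the tangent plane to the strip at an interior point. The analytic map $\exp|_\Pi$ is a totally geodesic isometric immersion on an open subset of $\Pi$, hence on all of $\Pi$. This is a flat containing $\gamma_v$.

\smallskip
\emph{Case 2: this bundle is zero.} Suppose that $E$ carries a zero exponent. By Lemma~\ref{l.zero} there are a recurrent vector $v\in N_0$ and a non-zero element $(w,u)\in E(v)$ with $w,u\in\cP(v)$. We have $u\ne0$, for otherwise $w\in\ker\Psi_v$.

Choose $t_k\to\infty$ such that $g^{t_k}v\to v$ and $u(t_k)$ converges to some $u_\infty$. Then $|u_\infty|=|u|$, and $B(v)u_\infty=0$ by continuity. By \eqref{e.shear},
$$
t_k^{-1}Dg^{t_k}(w,u)\longrightarrow(u_\infty,0).
$$
The vectors on the left lie in $\ker D\Phi$, so the limit does too. Thus $0\ne u_\infty\in\ker\Psi_v$, a contradiction.
\end{proof}

\section{Closing orbits inside the singular set}\label{s.closing}

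In Sections~\ref{ss.closing} and~\ref{ss.count} we assume that $\mu$ has no zero exponent along $E$. We adapt the closing lemma of \cite{K} to the non-compact manifold $N$. As in the theory of maps with singularities \cite{KSt}, this is possible because the size of the charts is tempered.

\subsection{A closing lemma on the regular part}\label{ss.closing}

\begin{Prop}\label{p.closing}
There is a compact set $\Lambda\subset N$ of positive measure with the following property. For every $\varepsilon\in(0,a)$ there is $\delta>0$ such that, if $k\ge1$, $v\in\Lambda$, $f^kv\in\Lambda$ and $d(v,f^kv)<\delta$, then there are $v'\in N$ and $\tau>0$ with
$$
g^\tau v'=v',\qquad |\tau-ka|<\varepsilon,\qquad d(g^tv,g^tv')<\varepsilon\quad(0\le t\le ka).
$$
\end{Prop}

\begin{proof}
\emph{Step 1: Poincar\'e maps.} For $v\in N$ consider the map
$$
(z,s)\mapsto g^s\theta_v(z),\qquad z\in E(v),\ s\in\RR .
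$$
Read in the chart $\theta_v$ of Lemma~\ref{l.regular}, it has derivative the identity at the origin and second derivative $O(1/\sigma(v))$. It is therefore a flow box for $N$ at $v$, of size comparable to $\sigma(v)$.

By Lemma~\ref{l.tempered}, $\sigma(fv)$ is comparable to $\sigma(v)$. So there is a constant $C_1$ such that the relation
$$
f(\theta_v(z))=g^{s_v(z)}\,\theta_{fv}(P_v(z))
$$
defines $P_v(z)\in E(fv)$ and $s_v(z)\in\RR$ for all $z\in E(v)$ with $|z|\le\sigma(v)/C_1$. These maps satisfy
$$
P_v(0)=0,\quad DP_v(0)=Df|_{E(v)},\quad \|D^2P_v\|\le \frac{C_1}{\sigma(v)},\quad |s_v(z)|\le C_1|z|.
$$

\emph{Step 2: Lyapunov norms.} Write $E=E^s\oplus E^u$. Let $\lambda>0$ be smaller than the absolute values of all exponents of $f$ along $E$. Put $\kappa=e^{-\lambda/2}$ and $\eta=\lambda/4$, and choose $\zeta>0$ with
$$
Q:=e^\eta(\kappa+\zeta)<1 .
$$

The standard construction \cite[Supplement]{KH} gives measurable norms $\|\cdot\|_v$ on $E(v)$ such that:
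\begin{itemize}
\item the norm of a vector is the maximum of the norms of its two components;
\item $Df|_{E^s}$ and $Df^{-1}|_{E^u}$ have norm at most $e^{-\lambda}$;
\item $|z|\le\|z\|_v\le\ell(v)|z|$ for a tempered function $\ell\ge1$.
\end{itemize}
Since $\sigma$ is tempered, we can enlarge $\ell$ so that $P_v$ is defined on the ball $\|z\|_v\le1/\ell(v)$ and its derivative is $\ell(v)$-Lipschitz there for the new norms. By the tempering kernel lemma \cite[Supplement]{KH}, we can also require $\ell(f^{\pm1}v)\le e^\eta\ell(v)$.

By Lusin's theorem there is a compact set $\Lambda\subset N$ of positive measure on which the splitting and the norms are continuous and $\ell$ is bounded by a constant $L$.

\emph{Step 3: a cyclic sequence of maps.} Let $v$ and $k$ be as in the statement. For $0\le j\le k$ put
$$
v_j=f^jv,\qquad \omega_j=e^{-\eta\min(j,k-j)} .
$$
Then $\ell(v_j)\le L/\omega_j$. Fix a small $\rho>0$, independent of $v$ and $k$. On the ball of radius $\rho\,\omega_j$, the map $P_{v_j}$ differs from its linear part by a map that fixes $0$ and has Lipschitz constant at most $L\rho$.

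Sliding along the flow gives a map $\Theta$ from a neighborhood of $0$ in $E(v_k)$ to $E(v_0)$, defined by
$$
\theta_{v_k}(z)=g^{s(z)}\theta_{v_0}(\Theta z),\qquad s(z)=O(|z|+\delta).
$$
Recall that $\Lambda$ is a compact subset of $N$ on which the splitting and the norms are continuous. Hence, for small $\delta$, the map $\Theta$ is defined on a ball of fixed radius. As $\delta\to0$, it becomes uniformly $C^1$-close to a linear map that preserves the splittings and is almost isometric.

Replace $P_{v_{k-1}}$ by $\Theta\circ P_{v_{k-1}}$. Note that the linear part of $P_{v_{k-1}}$ is bounded independently of $v$ and $k$, because $v_k\in\Lambda$. Choosing first $\rho$ and then $\delta$ small, we obtain maps
$$
A_j+R_j\colon\{z\in E(v_j):\|z\|\le\rho\,\omega_j\}\to E(v_{j+1}),\qquad j\in\ZZ/k\ZZ,
$$
with the following properties:
\begin{itemize}
\item $A_j$ is linear and preserves the splittings, and $A_j|_{E^s}$ and $A_j^{-1}|_{E^u}$ have norm at most $\kappa$;
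\item $\Lip R_j\le\zeta$;
\item $R_j(0)=0$ for $j\ne k-1$, and $\|R_{k-1}(0)\|\le e^{-\eta}(1-Q)\rho$.
\end{itemize}

\emph{Step 4: a fixed point.} On cyclic sequences $\mathbf z=(z_j)$ use the norm $\|\mathbf z\|_*=\max_j\|z_j\|/\omega_j$. On the ball $\|\mathbf z\|_*\le\rho$ define
$$
(\cT\mathbf z)^s_{j+1}=A_jz_j^s+R_j^s(z_j),\qquad
(\cT\mathbf z)^u_j=A_j^{-1}\big(z^u_{j+1}-R^u_j(z_j)\big).
$$
The ratio of consecutive weights is at most $e^\eta$. Hence $\cT$ is $Q$-Lipschitz, and $\|\cT0\|_*\le(1-Q)\rho$. So $\cT$ has a fixed point in the ball, and this fixed point satisfies $z_{j+1}=(A_j+R_j)(z_j)$ for every $j$.

The vector $v'=\theta_{v_0}(z_0)\in N$ is therefore periodic. The sum $\sum_j\omega_j$ is bounded independently of $k$. So the orbit of $v'$ passes through $\theta_{v_j}(z_j)$ at time $ja+O(\rho)$ for $0\le j<k$, and it returns to $v'$ at time $ka+O(\rho+\delta)$. The required estimates follow when $\rho$ and $\delta$ are small.
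\end{proof}

\subsection{Approximation and counting}\label{ss.count}

\begin{Prop}\label{p.count}
Conclusion (b) of Theorem~\ref{t.measure} holds for $\mu$.
\end{Prop}

\begin{proof}
Almost every $v\in\Lambda$ is generic for $\mu$, and has arbitrarily large iterates $f^kv\in\Lambda$ arbitrarily close to $v$. Proposition~\ref{p.closing} then gives closed orbits in $N\subset\Sing$ whose measures converge to $\mu$.

For the count, fix $\alpha>0$, and let $B_k(v,\varrho)$ denote the Bowen balls of $f$. By the Brin--Katok formula \cite{BK}, there are $\varrho\in(0,a)$, $k_0\ge 1$ and a set $\Lambda'\subset\Lambda$ of positive measure such that
$$
\mu(B_k(v,\varrho))\le e^{-k(ah_\mu-\alpha)}\qquad(v\in\Lambda',\ k\ge k_0).
$$
Let $\delta$ be given by Proposition~\ref{p.closing} for $\varepsilon=\varrho/4$. Passing to a subset, we may assume that $\Lambda'$ has diameter less than $\delta$.

By the ergodic theorem, for all large $k$ the points of $\Lambda'$ that return to $\Lambda'$ at some time in $[k,(1+\alpha)k]$ form a set of measure at least $\mu(\Lambda')/2$. A maximal $(k,\varrho)$-separated subset of it has at least $\frac12\mu(\Lambda')e^{k(ah_\mu-\alpha)}$ elements.

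Closing these orbits gives as many periodic vectors in $\Sing$. They are $(k,\varrho/2)$-separated and have period at most $T_k=(1+\alpha)ka+1$. The flow has unit speed, so a single orbit contains at most $2T_k/\varrho+1$ of them. Hence
$$
\liminf_{T\to\infty}\frac1T\log\cN(T)\ge\frac{ah_\mu-\alpha}{(1+\alpha)a}.
$$
Now let $\alpha\to0$.
\end{proof}

\subsection{Proofs of the results for analytic metrics}

Theorem~\ref{t.measure} follows from Lemma~\ref{l.zero} and Propositions~\ref{p.dichotomy} and~\ref{p.count}.

\begin{proof}[Proof of Theorem~\ref{t.anosov}]
Suppose that the flow is not Anosov. By Eberlein's theorem, $\Sing$ is non-empty, so it carries an ergodic measure. Apply Theorem~\ref{t.measure} to this measure. In case (b) there is a non-hyperbolic closed geodesic. In case (a), $M$ contains a flat, and hence a compact flat by \cite{BS}. A compact flat contains a closed geodesic, and this geodesic is singular.
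\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.hyp}]
The universal cover is Gromov hyperbolic, so $M$ has no flats. Thus (b) holds for every ergodic measure on $\Sing$. This gives the density statement and, by the variational principle, the lower bound on the growth of $\cN(T)$.

For the upper bound, fix $\varrho$ smaller than one tenth of the injectivity radius of $M$. Consider two closed orbits with periods in $(T-\varrho,T]$ that stay $\varrho$-close during the time interval $[0,T]$. They are freely homotopic, so they have lifts at bounded distance. They must coincide: otherwise there would be a flat strip, and hence a flat, as in the proof of Proposition~\ref{p.dichotomy}.

So the number of closed orbits in $\Sing$ with period in $(T-\varrho,T]$ is at most the largest cardinality of a $(T,\varrho)$-separated subset of $\Sing$. Summing over the $O(T)$ intervals of length $\varrho$ that cover $(0,T]$, we get
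$$
\limsup_{T\to\infty}\frac1T\log\cN(T)\le\htop(g^1|_{\Sing}).\qedhere
$$
\end{proof}

\section{Smooth metrics with a prescribed singular set}\label{s.smooth}

Here we prove Theorem~\ref{t.smooth}. For $n\ge3$, fix a closed $n$-manifold $M$ of constant curvature $-1$ containing a closed, connected, embedded, two-sided, totally geodesic hypersurface $\Sigma$. Such manifolds exist in every dimension \cite{Mi}. For some $t_1\in(0,1)$, the metric on a collar $(-t_1,t_1)\times\Sigma$ is $dt^2+\cosh^2t\;ds_\Sigma^2$.

\subsection{Flattening the normal direction over a closed set}

The following is a variant of the familiar warped product deformation, in which the warping function also depends on the point of $\Sigma$.

\begin{Prop}\label{p.metric}
For every closed set $D\subset\Sigma$ there is a $C^\infty$ metric of nonpositive curvature on $M$ such that:
\begin{itemize}
\item $\Sigma$ is totally geodesic, and its induced metric is a constant multiple of $ds_\Sigma^2$;
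\item the singular geodesics are exactly the geodesics of $\Sigma$ contained in $D$.
\end{itemize}
\end{Prop}

\begin{proof}
Choose a smooth function $b\ge0$ on $\Sigma$ whose zero set is $D$. Choose a smooth even function $F>0$ such that
$$
F=\cosh t\ \text{ for }|t|\ge t_1/2,\qquad F''>0\ \text{ for }t\neq0,\qquad F''=t^2\ \text{ near }0 .
$$
To obtain $F$, prescribe $F''$ with these properties and with integral $\sinh(t_1/2)$ over $[0,t_1/2]$, and integrate twice. The result is positive, since $F\ge\cosh(t_1/2)-(t_1/2)\sinh(t_1/2)>0$.

Let $\chi$ be a smooth function with support in $(-t_1/2,t_1/2)$ that equals $t^2/2$ near $0$. For small $\beta>0$, replace the metric on the collar by
$$
dt^2+\psi^2\,ds_\Sigma^2,\qquad \psi(t,x)=F(t)+\beta\,b(x)\chi(t).
$$
This is a smooth metric on $M$, unchanged for $|t|\ge t_1/2$.

The level $\Sigma_t=\{t\}\times\Sigma$ is umbilic, with principal curvature $H=\psi_t/\psi$. For small $\beta$, its intrinsic sectional curvature $K_t$ is at most $-k_0$, where $k_0>0$ is independent of $t$ and $\beta$. At $t=0$ we have $H=0$ and $\psi=F(0)$, which gives the first assertion.

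Every tangent plane in the collar has an orthonormal basis of the form $\{\cos\vartheta\,e+\sin\vartheta\,\partial_t,\ e'\}$, with $e,e'$ orthonormal and tangent to $\Sigma_t$. By the Gauss, Codazzi and Riccati equations, its curvature is
\begin{equation}\label{e.curv}
\cos^2\vartheta\,\big(K_t(e,e')-H^2\big)-\sin^2\vartheta\,\frac{\psi_{tt}}{\psi}\pm2\sin\vartheta\cos\vartheta\;e(H).
\end{equation}

Near $t=0$ we have $\psi_{tt}=t^2+\beta b\ge t^2$, and elsewhere $F''$ is bounded away from zero. So for small $\beta$ we have $\psi_{tt}/\psi\ge c\,t^2$ on the collar, with $c>0$ independent of $\beta$. Also $|e(H)|\le C\beta|t|$, because $\chi$ and $\chi'$ vanish at $0$. If $C^2\beta^2<k_0c$, the expression \eqref{e.curv} is therefore negative for $t\ne0$. For $t=0$ it equals
$$
\cos^2\vartheta\,K_0(e,e')-\sin^2\vartheta\,\frac{\beta\,b(x)}{F(0)} .
$$

Thus the curvature is nonpositive. It vanishes exactly on the planes that are based at a point of $\{0\}\times D$ and contain $\partial_t$. A singular geodesic is tangent to a plane of zero curvature at each of its points, so it lies in $\{0\}\times D$. Conversely, along a geodesic of $\Sigma$ contained in $D$, the normal field $\partial_t$ is parallel and spans with the velocity a plane of zero curvature. By semidefiniteness of the Jacobi operator, it is a Jacobi field.
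\end{proof}

\subsection{Thin invariant sets}

From now on, $g^t$ is the geodesic flow of $(\Sigma,ds_\Sigma^2)$ and $\pi\colon S\Sigma\to\Sigma$ is the projection. We denote Hausdorff dimension by $\dim_H$.

\begin{Lm}\label{l.thin}
Let $\Omega\subset S\Sigma$ be a compact invariant set with $\Omega=-\Omega$ and $\dim_H\Omega<2$. Then every geodesic of $\Sigma$ contained in $\pi(\Omega)$ has its velocity in $\Omega$.
\end{Lm}

\begin{proof}
Suppose that a geodesic $\gamma\subset\pi(\Omega)$ has velocity outside $\Omega$. By invariance and symmetry, $\pm\dot\gamma(s)\notin\Omega$ for all $s$. Let $I$ be a short embedded open arc of $\gamma$, and put $A=\Omega\cap\pi^{-1}(I)$. Since $\pi$ is Lipschitz and $\pi(A)=I$, we have $\dim_HA\ge1$.

No vector of $A$ is tangent to $I$. So the map
$$
\pi^{-1}(I)\times\RR\to S\Sigma,\qquad (v,t)\mapsto g^tv,
$$
is an immersion at each point of $A\times\{0\}$, and hence is bi-Lipschitz near each such point. It sends $A\times\RR$ into $\Omega$. Cover $A$ by countably many small pieces $A'$, and use the inequality $\dim_H(A'\times[0,\epsilon])\ge\dim_HA'+1$. This gives $\dim_H\Omega\ge2$, a contradiction.
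\end{proof}

\begin{Lm}\label{l.embed}
For every subshift $Y$ there is a compact invariant set $\Gamma\subset S\Sigma$ such that $\Gamma\cap(-\Gamma)=\emptyset$, $\dim_H\Gamma<2$, and the flow on $\Gamma$ is topologically conjugate to a suspension over $Y$ with a continuous roof function.
\end{Lm}

\begin{proof}
Since $\dim\Sigma\ge2$, the flow is Anosov and has a closed orbit $O$ with a transverse homoclinic orbit $O'$. The compact set $O\cup O'$ is disjoint from its image under $v\mapsto-v$. Indeed, $O\ne-O$, and $-O'$ is homoclinic to $-O$. So $O\cup O'$ has a neighborhood $U$ with $U\cap(-U)=\emptyset$. By the Birkhoff--Smale theorem \cite{KH}, $U$ contains a compact invariant set conjugate to a suspension over $\{0,1\}^\ZZ$. Let $r_0>0$ be the minimum of its roof function.

Suppose that $Y\subset\{1,\dots,k\}^\ZZ$. For a large integer $L$, replace each symbol $j$ by the word $10^{L+j}$. The resulting sequences and their shifts form a subshift of $\{0,1\}^\ZZ$. Its first return map to the cylinder $\{x_0=1\}$ is conjugate to $Y$. The corresponding compact invariant set $\Gamma\subset U$ is a suspension over $Y$ with roof at least $Lr_0$. So its topological entropy $h$ is at most $(\log k)/(Lr_0)$. Choose $L$ so that $h<1/2$.

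In curvature $-1$ there are $\epsilon_0,C>0$ with the following property: if $d(g^tv,g^tv')\le\epsilon_0$ for $|t|\le T$, then $v'$ is within $Ce^{-T}$ of the orbit segment $g^{[-1,1]}v$. The set $\Gamma$ is covered by at most $e^{2T(h+o(1))}$ such two-sided Bowen balls. Each of them is covered by $O(e^T)$ balls of radius $O(e^{-T})$. Hence $\dim_H\Gamma\le1+2h<2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.smooth}]
Take $\Gamma$ from Lemma~\ref{l.embed}, and apply Proposition~\ref{p.metric} with $D=\pi(\Gamma)$. By Lemma~\ref{l.thin} applied to $\Omega=\Gamma\cup(-\Gamma)$, the geodesics of $\Sigma$ contained in $D$ are exactly those with velocity in $\Omega$. The metric of $\Sigma$ has been multiplied by a constant, which only multiplies the roof function by a constant. After this rescaling, $\Sing=\Gamma\sqcup(-\Gamma)$. Finally, $\pi_1(M)$ is Gromov hyperbolic because $M$ also carries a metric of curvature $-1$.
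\end{proof}

\end{document}
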